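# Every measurable cardinal can be strongly compact

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relative to a proper class of supercompact cardinals, it is consistent with ZFC + GCH that there is a proper class of measurable cardinals and every one of them is strongly compact. Relative to ω supercompact cardinals, the first ω measurable cardinals can all be strongly compact. This solves the problem left open by the Kimchi–Magidor theorem, which handles finitely many cardinals.

## 1. Introduction

Every supercompact cardinal is strongly compact, and every strongly compact cardinal is measurable. Magidor [M] showed that the least strongly compact cardinal can be the least supercompact cardinal, and that it can instead be the least measurable cardinal. This raises the question whether either coincidence can hold throughout the universe.

At the supercompact end the answer is known. Kimchi and Magidor [KM] made the strongly compact and supercompact cardinals coincide, except at measurable limit points. Apter and Shelah [AS] obtained this level by level, preserving GCH and cofinalities.

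At the measurable end, the best known result is due to Kimchi and Magidor [KM]: for each *finite* $n$, the first $n$ measurable cardinals can be strongly compact. A proof appears in Apter–Cummings [AC1]. The refinements of Sargsyan [S] and Apter–Kaplan–Poveda [AKP] also concern finitely many cardinals. For a proper class, Apter and Cummings [AC2] obtained coincidence with the *strong* cardinals. Whether the first $\omega$ measurable cardinals can be strongly compact, and whether the two notions can coincide on a proper class, are long-standing problems (see the concluding remarks of [A]). To my knowledge both have remained open. We solve both.

**Theorem.** *Assume GCH. Let $K$ be a nonempty set or a proper class of supercompact cardinals with no inaccessible limit point. If $K$ is a set, assume there is no measurable cardinal above $\sup K$. If $K$ is a proper class, work in Gödel–Bernays set theory with global choice. Then there is a cofinality-preserving forcing extension satisfying ZFC + GCH in which, for every $\delta$,*
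$$\delta\text{ is measurable}\iff\delta\text{ is strongly compact}\iff\delta\in K.$$

**Corollary.**

1. *If ZFC is consistent with infinitely many supercompact cardinals, then ZFC + GCH is consistent with the existence of infinitely many measurable cardinals, the first $\omega$ of which are the first $\omega$ strongly compact cardinals.*
2. *If ZFC is consistent with a proper class of supercompact cardinals, then ZFC + GCH is consistent with "there is a proper class of measurable cardinals, and every measurable cardinal is strongly compact".*

### The idea

Suppose we destroy the measurable cardinals just below $\kappa$ and try to lift a supercompactness embedding. The image forcing must destroy the measurable cardinals in a long interval above $\kappa$, including those we want to keep in the real extension. The finite argument removes these one at a time by further ultrapowers, and this breaks down for infinitely many.

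We instead use one poset $L$ that destroys all the larger members of $K$ at once. The embedding lifts after forcing with $L$ and one Cohen poset. The final model $W$ contains no $W$-generic filter for $L$. It does contain the *germ*, modulo bounded sets, of a $\kappa$-sequence of such filters. This germ yields a generic filter over an ultrapower of $W$ by a measure on $\kappa$, and that suffices for strong compactness. We add further germs, for Cohen subsets of the larger members of $K$, so that their own embeddings lift.

Several ingredients come from earlier work.

- Combining a supercompactness embedding, a normal ultrapower and term forcing is Magidor's method (see [AC1], [C]).
- The destruction of measurability by $L$ follows Kunen and Paris [KP].
- Giving the two sides of an embedding different parts of a generic object is in the spirit of [AS].
- Germs are closely related to the ascent paths, intersection models and limit ultrafilters of Rinot, You and Yuan [RYY].

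## 2. Tools

Posets are preorders with a weakest element $1$, and $q\le p$ means that $q$ is stronger. The terms *$\eta$-closed* and *$\eta$-directed closed* refer to families indexed by ordinals less than $\eta$. We write $\mathrm{Add}(\alpha)$ for $2^{<\alpha}$ ordered by reverse inclusion. An *Easton support* is one that is bounded below every inaccessible cardinal.

A *dense embedding* preserves and reflects the order and has dense range. A *projection* $\pi$ preserves the order and $1$, and whenever $q\le\pi(p)$ there is $p'\le p$ with $\pi(p')\le q$.

Entries of conditions in iterations are names forced by $1$ to be conditions. We identify names forced by $1$ to be equal, use representatives of least rank, and suppress trivial entries.

### Quoted results

**(F1)** (Laver [L].) If $\kappa$ is supercompact, there is $\ell:\kappa\to V_\kappa$ such that for all cardinals $\lambda\ge\kappa$ and all $x\in H(\lambda^+)$, some ultrapower $j$ by a normal fine measure on $P_\kappa(\lambda)$ has $j(\ell)(\kappa)=x$.

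**(F2)** (Hamkins [H].) Let $V[G]$ be an extension by $\mathrm{Add}(\omega)*\dot Q$, where $\dot Q$ is forced to be $\omega_2$-closed. Let $k$ be the ultrapower of $V[G]$ by a normal measure on $\delta$. Then $\delta$ is measurable in $V$, and $k((V_\delta)^V)\subseteq V$.

The next three facts are standard; see [C].

**(F3)** (Easton's lemma.) If $\eta$ is regular, $P$ is $\eta$-c.c. and $A$ is $\eta$-closed, then forcing with $A$ over $V^P$ adds no sequences of ordinals of length less than $\eta$.

**(F4)** Let $M$ be an inner model closed under $\nu$-sequences. This closure persists when $V$ and $M$ are both extended by a poset in $M$ of size at most $\nu$. If $A\in M$ is $\nu^+$-closed in $M$ and $|\mathcal P(A)\cap M|\le\nu^+$, then every condition of $A$ belongs to an $M$-generic filter in $V$.

**(F5)** An elementary $j:V\to M$ lifts to $V[G]\to M[J]$ if $J$ is $M$-generic for the image poset and $j''G\subseteq J$. Suppose $j$ is the ultrapower by a normal measure on $\kappa$, and the forcing adds no $\kappa$-sequences of ordinals. Then $j''G$ generates such a $J$ in the Boolean completion, and the lift is the ultrapower by a normal measure in $V[G]$.

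### Combs

A *comb* $X$ consists of an Easton support iteration $\langle B_\alpha,\dot Q_\alpha\rangle$, its *trunk*, together with a set of further coordinates, its *teeth*. Each tooth $x$ is *attached* at an ordinal $\mathrm{at}(x)$ and carries a $B_{\mathrm{at}(x)}$-name $\dot Q_x$ for a poset. For a trunk coordinate $\alpha$ put $\mathrm{at}(\alpha)=\alpha$.

A condition $p$ assigns to each coordinate $x$ a $B_{\mathrm{at}(x)}$-name $p(x)$ for an element of $\dot Q_x$. Its trunk part has Easton support. There is no restriction on its support among the teeth. Writing $p{\restriction}\alpha$ for the trunk part below $\alpha$, we set
$$q\le p\iff q{\restriction}\mathrm{at}(x)\Vdash q(x)\le p(x)\text{ for every }x.$$

Let $p^{\gamma}$ be the part of $p$ on coordinates attached at or above $\gamma$. In $V^{B_\gamma}$, let $\mathrm{Tail}_\gamma(X)$ be $\{p^\gamma:p\in X\}$, ordered by putting $q\le r$ if $b\cup q\le b\cup r$ for some $b$ in the generic filter on $B_\gamma$.

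**Lemma 1.** *Let $X$ be a comb.*

(a) *If $X^-$ is $X$ without the tooth $x$, then $X$ is equivalent to $X^-*\dot Q_x$.*

(b) *Replace all coordinates attached at or above $\gamma$ by a single trunk stage $\gamma$ with iterand $\mathrm{Tail}_\gamma(X)$. Replacing $p^\gamma$ by its check name densely embeds $X$ into the resulting comb.*

(c) *Suppose each $\dot Q_x$ with $\mathrm{at}(x)\ge\gamma$ is forced to be $\eta$-directed closed, and no inaccessible lies in $(\gamma,|B_\gamma|\cdot\eta]$. If $\dot D$ names a directed subset of $\mathrm{Tail}_\gamma(X)$ of size less than $\eta$, then some ground model condition $m$ is forced by $1$ to be a lower bound for $\dot D$.*

(d) *Names for dense embeddings of the posets on the teeth induce a dense embedding of combs.*

*Proof.* For (a), extend a condition of $X^-$ to force a given name for an element of $\dot Q_x$ to equal a $B_{\mathrm{at}(x)}$-name. Part (d) follows from the maximal principle, applied at each tooth.

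For (b), density follows by deciding the name at stage $\gamma$. If $b$ forces $q\le r$ in the tail, then $b'\cup q\le b'\cup r$ for densely many $b'\le b$. The order is defined by forcing statements, so $b\cup q\le b\cup r$. The converse is immediate.

For (c), at most $|B_\gamma|\cdot\eta$ conditions can be forced into $\dot D$. The union of their trunk supports is therefore Easton. Let $m$ be trivial on the trunk outside this union. At the other coordinates $x$ of the tail, let $m(x)$ name a lower bound of $\{q(x):q\in\dot D\}$ if this set is directed, and $1$ otherwise. By induction on $\mathrm{at}(x)$, the condition $m{\restriction}\mathrm{at}(x)$ forces $q{\restriction}\mathrm{at}(x)$ into the generic filter for all $q\in\dot D$. Hence it forces that the set in question is directed. ∎

**Lemma 2 (master conditions).** *Let $e:V\to M$ be elementary with critical point $\kappa$, where $M$ is closed under $\nu$-sequences and $\kappa\le\nu<e(\kappa)$. Let $X$ be a comb of size at most $\nu$ with $B_\alpha\in V_\kappa$ for $\alpha<\kappa$. Suppose that all coordinates attached at or above $\kappa$ are forced to be $\kappa$-directed closed, and that the trunk of $e(X)$ uses $\mathrm{Tail}_\kappa(X)$ at stage $\kappa$.*

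*Then there is $m\in e(X)$, supported on coordinates attached at or above $e(\kappa)$, such that for all $p\in X$,*
$$(p{\restriction}\kappa)^\frown\langle\check{p^\kappa}\rangle\cup m\le e(p^\kappa).$$

*Proof.* Since $e{\restriction}X\in M$, there is in $M$ an $e(B_\kappa)$-name $\dot D$ for the pointwise image under $e$ of the generic filter at stage $\kappa$. The map $e$ fixes $B_\kappa$ pointwise, so $\dot D$ is forced to be directed in $\mathrm{Tail}_{e(\kappa)}(e(X))$. It has size at most $\nu<e(\kappa)$. Take $m$ from Lemma 1(c) in $M$. The condition $(p{\restriction}\kappa)^\frown\langle\check{p^\kappa}\rangle$ forces $e(p^\kappa)\in\dot D$, so the inequality follows from Lemma 1(b). ∎

### Reduced powers

For a poset $R$ and a regular cardinal $\mu$, let ${}^\mu R$ be the full support power. Let ${}^\mu R/\mathrm{bd}$ have the same conditions, with
$$s\le r\iff s_\xi\le r_\xi\text{ for all sufficiently large }\xi<\mu.$$
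A dense embedding $R\to R'$ induces, entry by entry, a dense embedding of the reduced powers.

If $R$ is $\mu$-directed closed, then so is ${}^\mu R/\mathrm{bd}$. Indeed, for a directed family of size less than $\mu$, all order relations among its members hold entrywise beyond a single bound.

## 3. The forcing

Until Section 7, assume GCH and let $K$ be a nonempty **set** of supercompact cardinals with no inaccessible limit point. We make no assumption yet about cardinals above $\sup K$.

For $\kappa\in K$, put $\kappa^-=\sup(\{\omega\}\cup(K\cap\kappa))<\kappa$, and fix a Laver function $\ell_\kappa$. Every inaccessible $\delta\le\sup K$ lies in exactly one interval $(\kappa^-,\kappa]$.

By recursion we designate certain cardinals as *sites*, and certain sites as *active*. An active site $\alpha\in(\kappa^-,\kappa)$ carries a regular cardinal $\lambda_\alpha\in(\alpha,\kappa)$ and names $\dot Q_\alpha$ and $\dot Q^\mu_\alpha$ for $\mu\in K\cap\alpha$.

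A **site** is a Mahlo cardinal $\alpha$ in one of the intervals $(\kappa^-,\kappa)$ such that $\alpha>\lambda_\beta$ for every active $\beta<\alpha$. A **level** is a site or an element of $K$. We first describe the posets determined by these data, and then give the rule for activity.

### The posets

- The Easton iteration $B$ uses $\mathrm{Add}(\omega)$ at stage $0$ and $\dot Q_\alpha$ at each active site $\alpha$. Its other stages are trivial.

- For $\mu\in K$, define a comb $R_\mu$ in $V^{B_\mu}$. Its trunk $L_\mu$ uses $\mathrm{Add}(\alpha)\times\dot Q_\alpha^\mu$ at active sites $\alpha>\mu$, uses $\mathrm{Add}(\alpha)$ at inactive sites $\alpha>\mu$, and is trivial elsewhere. For each $\theta\in K$ above $\mu$, it has a tooth $\mathrm{Add}(\theta)$ attached at $\theta$.

- For $\kappa\in K$, let $C_\kappa$ be the Easton product of the posets $\mathrm{Add}(\alpha)$, where $\alpha$ ranges over the sites in $(\kappa^-,\kappa)$ that are measurable in $V$. The product and its factors are computed in $V^{B_{\kappa^-}}$.

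**Our forcing $P$ is the comb with trunk $B$ and, for each $\kappa\in K$, the tooth $C_\kappa$ attached at $\kappa^-$ and the tooth ${}^\kappa R_\kappa/\mathrm{bd}$ attached at $\kappa$.**

We also need some enlargements of $P$. Let $R_\mu[Z]$ be $R_\mu$ with only the teeth at members of $Z$ retained, so $R_\mu[\emptyset]=L_\mu$. A *decoration* is a function $z$ with $\mathrm{dom}(z)\subseteq K$ and $z(\mu)\subseteq K\setminus(\mu+1)$. The comb $P[z]$ is $P$ with two extra teeth for each $\mu\in\mathrm{dom}(z)$:
$$\mathrm{Add}(\mu)\text{ attached at }\mu^-,\qquad R_\mu[z(\mu)]\text{ attached at }\mu.$$

### Cuts

Assign level $\alpha$ to stage $\alpha$ of any of the trunks, to any tooth $\mathrm{Add}(\alpha)$, and to the factor $\mathrm{Add}(\alpha)$ of $C_\kappa$.

For $\gamma\ge\omega$ and a condition $p$, obtain $p_{\le\gamma}$ by replacing all entries of level greater than $\gamma$ by $1$. On the teeth of $P[z]$ this is done inside the names, and in a power of $R_\mu$ it is done in every entry. The initial Cohen real is kept. Let $p_{>\gamma}$ be the complementary part.

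For any of our posets $S$, write $S_{\le\gamma}$ and $S_{>\gamma}$ for the sets of these parts. For $p\in S_{\le\gamma}$ and $a\in S_{>\gamma}$, let $p\wedge a$ be the condition with those two parts. The poset $P[z]_{\le\gamma}$ depends only on the data at sites $\le\gamma$.

### The rule for activity

A site $\alpha\in(\kappa^-,\kappa)$ is **active** if the following hold.

**(A1)** The cardinal $\alpha$ is measurable, and $\ell_\kappa(\alpha)$ is a tuple $(\lambda,\dot Q,\langle\dot Q^\mu:\mu\in K\cap\alpha\rangle)\in H(\lambda^+)$ with $\lambda>\alpha$ regular.

**(A2)** $\dot Q$ is a $B_\alpha$-name, and each $\dot Q^\mu$ is a $B_\mu*(\dot L_\mu{\restriction}\alpha)$-name, for an $\alpha$-directed closed poset.

**(A3)** If these names are used at stage $\alpha$, then for every decoration $z$ the resulting poset $P[z]_{\le\alpha}$ preserves cofinalities and GCH, and forces that there is no measurable cardinal in $(\alpha,\lambda]$.

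In that case $\lambda_\alpha$, $\dot Q_\alpha$ and $\dot Q_\alpha^\mu$ are the components of the tuple. These clauses refer only to the tuple and to earlier data, so the recursion is well defined.

### Sizes and closure

Let $\alpha$ be a level. It is Mahlo, and the data at each smaller site lie in $V_\alpha$. Thus $B_\alpha$ and $L_\mu{\restriction}\alpha$, for $\mu<\alpha$, are $\alpha$-c.c. and contained in the $V_\alpha$ of their respective ground models. In particular, names for conditions in $\mathrm{Add}(\alpha)$ have rank below $\alpha$. Since $K\cap\alpha$ is bounded in $\alpha$, counting gives
$$|P[z]_{\le\gamma}|<\alpha\ \text{ for }\gamma<\alpha,\qquad |P[z]_{\le\alpha}|\le\alpha\ \text{ unless $\alpha$ is an active site}.\tag{1}$$

By Lemma 1(c), each $R_\mu[Z]$ is $\mu^+$-directed closed in $V^{B_\mu}$. Hence, for $\kappa\in K$, every coordinate of $P[z]$ attached at or above $\kappa$ is forced to be $\kappa$-directed closed. Lemma 1(b,c) with $\gamma=1$ shows that $P[z]$ has the form required in (F2).

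## 4. Factoring and preservation

**Lemma 3.** *Let $S$ be $P[z]$, possibly with some of the extra teeth deleted, or with a reduced power replaced by the full power. Let $\gamma\ge\omega$, and let $\eta$ be the least level above $\gamma$. (If there is none, $S_{\le\gamma}=S$.)*

(a) *$S_{\le\gamma}$ is a complete suborder of $S$ of size less than $\eta$.*

(b) *There is an $\eta$-closed order $\preceq$ on $S_{>\gamma}$ such that $(p,a)\mapsto p\wedge a$ is a projection from $S_{\le\gamma}\times(S_{>\gamma},\preceq)$ onto $S$. More precisely, this map preserves order, and*
$$s\le p\wedge a\ \Longrightarrow\ s_{\le\gamma}\le p\ \text{ and }\ s_{\le\gamma}\wedge a'\le s\text{ for some }a'\preceq a.\tag{2}$$

(c) *If $G\subseteq S$ is generic, every sequence of ordinals of length less than $\eta$ in $V[G]$ belongs to $V[G_{\le\gamma}]$, where $G_{\le\gamma}=G\cap S_{\le\gamma}$.*

*Proof.* An entry of level at most $\gamma$ depends only on trunk entries below $\gamma$. So $s\mapsto s_{\le\gamma}$ preserves order.

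We first prove (b) for $R_\mu[Z]$, working in $V^{B_\mu}$. Put $a'\preceq a$ if $1\Vdash a'(x)\le a(x)$ at every coordinate $x$. Then $\wedge$ preserves order. Given $s\le p\wedge a$, for $x$ of level above $\gamma$ let $a'(x)$ name $s(x)$ if $s(x)\le a(x)$, and name $a(x)$ otherwise. Then $a'\preceq a$, and $s{\restriction}\mathrm{at}(x)$ forces $a'(x)=s(x)$. Induction on $\mathrm{at}(x)$ gives $s_{\le\gamma}\wedge a'\le s$.

Now consider $S$. On its trunk, and on the parts above $\gamma$ of its teeth $C_\kappa$ and $\mathrm{Add}(\mu)$, define $\preceq$ and $a'$ in the same way.

Each remaining tooth consists of one copy, or $\mu$ copies, of some $R_\mu[Z]$. There, let $a'\preceq a$ mean that $1$ forces $a'_\xi\preceq a_\xi$ for **every** copy $\xi$. To obtain (2), define $a'_\xi$ in $V^{B_\mu}$ as follows. If $s_\xi\le p_\xi\wedge a_\xi$, use the witness constructed above. Otherwise keep $a_\xi$. The condition $s{\restriction}\mu$ forces the first case for all large $\xi$ in a reduced power, and for all $\xi$ on the other teeth. Thus (2) holds. Order preservation again follows coordinate by coordinate.

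Every constituent of level above $\gamma$ is $\eta$-closed in the model where it is defined. A union of fewer than $\eta$ Easton sets of ordinals $\ge\eta$ is Easton. Taking names for lower bounds in every entry therefore shows that $\preceq$ is $\eta$-closed. This proves (b).

For (a), if $p\in S_{\le\gamma}$ and $p\le s_{\le\gamma}$, then $p\wedge s_{>\gamma}$ extends both $p$ and $s$. The size bound is obtained as in (1).

For (c), by (b) the model $V[G]$ is contained in an extension $V[G_{\le\gamma}\times H]$ by the product. Apply (F3). ∎

**Lemma 4.** *Every $P[z]$ preserves cofinalities and GCH.*

*Proof.* We claim that for each regular $\delta$, either $P[z]_{\le\delta}$ preserves cofinalities and GCH, or it has size at most $\delta$.

If there is no level $\le\delta$, this poset is $\mathrm{Add}(\omega)$. Otherwise let $\sigma$ be the supremum of the levels $\le\delta$, so that $P[z]_{\le\delta}=P[z]_{\le\sigma}$. If $\sigma$ is a level, use (A3) or (1).

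If $\sigma$ is not a level, a condition is determined by its cuts below $\sigma$, so there are at most $2^\sigma=\sigma^+$ conditions. This suffices when $\sigma<\delta$. When $\sigma=\delta$, the cardinal $\delta$ is inaccessible, so $K\cap\delta$ is bounded in $\delta$. By Easton support, each condition then belongs to a cut below $\delta$, and there are at most $\delta$ conditions. This proves the claim.

Let $G$ be generic. By Lemma 3(c), all $\delta$-sequences of ordinals lie in $V[G_{\le\delta}]$. In either case of the claim, no $V$-regular cardinal above $\delta$ acquires cofinality $\delta$. So cofinalities are preserved.

If $\nu$ is an infinite cardinal of cofinality $\delta$, then $\nu^\delta=\nu^+$ in $V[G_{\le\delta}]$, either by GCH there or by counting names. So $V[G]$ satisfies $\nu^{\mathrm{cf}(\nu)}=\nu^+$ for all infinite $\nu$, which implies GCH. ∎

## 5. Destroying measurability

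**Lemma 5.** *Let $G\subseteq P[z]$ be generic.*

(a) *Every measurable cardinal of $V[G]$ either belongs to $K$ or is a $V$-measurable cardinal above $\sup K$.*

(b) *If $\mu\in\mathrm{dom}(z)$ and $z(\mu)=\emptyset$, then no element of $K$ above $\mu$ is measurable in $V[G]$.*

*Proof.* (a) Let $\delta$ be measurable in $V[G]$, with normal ultrapower $k$. By (F2), $\delta$ is measurable in $V$. Suppose toward a contradiction that $\delta\in(\kappa^-,\kappa)$ for some $\kappa\in K$.

If $\delta$ is not a site, then $\delta\in(\beta,\lambda_\beta]$ for some active $\beta$. The next level above $\beta$ exceeds $\lambda_\beta$ and is inaccessible in $V[G_{\le\beta}]$. By Lemma 3(c), $\delta$ is already measurable in $V[G_{\le\beta}]$. This contradicts (A3).

If $\delta$ is a site, let $G_0=G\cap B_{\kappa^-}$. The tooth $C_\kappa$ adds a function $c:\delta\to2$ outside $V[G_0]$, all of whose proper initial segments lie in $V[G_0]$. Each such segment is $\tau^{G_0}$ for a name $\tau\in(V_\delta)^V$. Since $k(G_0)=G_0$, elementarity gives
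$$c=k(c){\restriction}\delta=\tau^{G_0}\quad\text{for some }\tau\in k((V_\delta)^V).$$
By (F2), $\tau\in V$. Hence $c\in V[G_0]$, a contradiction.

(b) By Lemma 1(a), write $V[G]=W^-[g]$, where $g$ is the generic filter on the extra tooth $L_\mu$ and $W^-$ is the extension by all other coordinates. Suppose $\theta\in K$, $\theta>\mu$, and $U$ is a normal measure on $\theta$ in $V[G]$.

The set of sites in $(\theta^-,\theta)$ belongs to $U$, because it contains all Mahlo cardinals in a club subset of $\theta$. For each such site $\alpha$, let $c_\alpha\subseteq\alpha$ be the Cohen set added by $g$ at stage $\alpha$. It is generic over $W^-[g{\restriction}\alpha]$ for an atomless poset, so
$$c_\alpha\notin W^-[g{\restriction}\alpha].\tag{3}$$
By normality there is $c\subseteq\theta$ with $c\cap\alpha=c_\alpha$ for $U$-almost all $\alpha$.

The poset $L_\mu$ has no entry of level $\theta$. Lemma 3(c) therefore gives $c\in V[G_{\le\theta}]\subseteq W^-[g{\restriction}\theta]$. Fix an $L_\mu{\restriction}\theta$-name $\dot c\in W^-$ for $c$.

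Since $L_\mu{\restriction}\theta$ is a direct limit, each $\zeta\in c$ is forced into $\dot c$ by a member of $g{\restriction}\beta$ for some $\beta<\theta$. Thus, for club many $\alpha<\theta$,
$$c\cap\alpha=\{\zeta<\alpha:\exists p\in g{\restriction}\alpha\ \ p\Vdash\zeta\in\dot c\},$$
where the forcing relation is that of $L_\mu{\restriction}\theta$ over $W^-$. The right side belongs to $W^-[g{\restriction}\alpha]$, contradicting (3). ∎

Lemmas 4 and 5 hold for all decorations, and their proofs do not require any particular site to be active. We now use them to verify (A3) in an ultrapower.

## 6. Strong compactness

Fix a generic $G\subseteq P$, let $W=V[G]$, and fix $\kappa\in K$. Let $\lambda>\sup K$ be regular, with no inaccessible cardinal in $(\sup K,\lambda]$. Take $\lambda$ large enough that all the posets $P[z]$, and the names for the combs and tails occurring in them, belong to $H(\lambda)$. Put
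$$C=\mathrm{Add}(\kappa)^{V[G\cap B_{\kappa^-}]},\qquad L=L_\kappa,\qquad P^\sharp=P[\{(\kappa,\emptyset)\}].$$
By Lemma 1(a), $P^\sharp$ is equivalent to $P*(\dot C\times\dot L)$.

### 6.1. An ultrafilter in a further extension

**Lemma 6.** *Over $W$, the poset $C\times L$ forces that there is a fine ultrafilter on the Boolean algebra $\mathcal P(P_\kappa(\lambda))^W$ which is closed under intersections of sequences in $W$ of length less than $\kappa$.*

*Proof.* Let $\dot T=\mathrm{Tail}_\kappa(P^\sharp)$. For $\mu\in K\cap\kappa$, separating off the tooth at $\kappa$ identifies $\mathrm{Tail}_\kappa(R_\mu)$ with a product $\mathrm{Add}(\kappa)\times\dot T^\mu$. By Lemma 1(c), $\dot T$ and the $\dot T^\mu$ are forced to be $\kappa$-directed closed.

By (F1), choose an ultrapower $j:V\to M$ by a normal fine measure on $P_\kappa(\lambda)$ with
$$j(\ell_\kappa)(\kappa)=(\lambda,\dot T,\langle\dot T^\mu:\mu\in K\cap\kappa\rangle).$$

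*Claim. In the construction of $j(P)$ in $M$, the cardinal $\kappa$ is an active site.*

The two constructions agree below $\kappa$. The cardinal $\kappa$ lies in $(\kappa^-,j(\kappa))$ and exceeds all earlier $\lambda_\beta$, so it is a site. It is measurable in $M$ because $\lambda\ge2^\kappa$. Clauses (A1) and (A2) now follow from the closure of $M$ under $\lambda$-sequences.

For (A3), let $z\in M$ be a decoration of $j(K)$. Let $F_z$ be the poset $j(P)[z]_{\le\kappa}$ that results from using the displayed names at $\kappa$. Define a decoration $z^*$ of $K$, with domain $(\mathrm{dom}(z)\cap\kappa)\cup\{\kappa\}$, by
$$z^*(\mu)=(z(\mu)\cap\kappa)\cup(K\setminus\kappa)\quad(\mu<\kappa),\qquad z^*(\kappa)=\emptyset.$$
There is a dense embedding $d_z:P[z^*]\to F_z$, defined as follows.

- The coordinates attached at or above $\kappa$ become stage $\kappa$ of the main trunk, whose iterand is $\dot T$.
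- For $\mu<\kappa$, in every copy of $R_\mu$ or $R_\mu[z^*(\mu)]$, the coordinates attached at or above $\kappa$ become stage $\kappa$ of that copy's trunk, whose iterand is $\mathrm{Add}(\kappa)\times\dot T^\mu$.
- The extra tooth $\mathrm{Add}(\kappa)$ becomes the factor at $\kappa$ of $j(C_\kappa)$.
- All other entries are unchanged.

This is a dense embedding by Lemma 1(b,d) and the fact that dense embeddings pass to reduced powers.

By Lemmas 4 and 5 applied to $z^*$, the poset $F_z$ preserves cofinalities and GCH over $V$, and forces that there is no measurable cardinal in $(\kappa,\lambda]$.

The same holds over $M$. Indeed, $|F_z|\le\lambda$, so $V$ and $M$ have the same dense subsets of $F_z$, and corresponding extensions have the same $H(\lambda^+)$. In particular, a measure on a cardinal $\le\lambda$ in the extension of $M$ is a measure in the extension of $V$. Cofinalities above $\lambda$, and GCH at and above $\lambda$, are preserved because of the size of $F_z$. This proves the claim.

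Taking $z=\emptyset$, we obtain a dense embedding $d:P^\sharp\to j(P)_{\le\kappa}$. We next find $m\in j(P)_{>\kappa}$ such that
$$d(p)\wedge m\le j(p)\quad\text{for all }p\in P.\tag{4}$$

On coordinates attached at or above $j(\kappa)$, use the condition given by Lemma 2 for $P^\sharp$, omitting the extra tooth.

For $\mu\in K\cap\kappa$, the embedding $j$ lifts through the small forcing $B_\mu$. Lemma 2 applies in $V^{B_\mu}$ to $R_\mu$ and gives a name $\dot m_\mu$. On the tooth ${}^\mu j(R_\mu)/\mathrm{bd}$, let $m$ be the constant sequence with value $\dot m_\mu$. Elsewhere let $m$ be trivial.

To check (4), note that $j$ fixes the following parts of $p$, since they have rank below $\kappa$: its trunk below $\kappa$, its entries on the teeth $C_\theta$ for $\theta\le\kappa$, and the part attached below $\kappa$ in each copy of $R_\mu$ for $\mu<\kappa$. These parts also occur in $d(p)$. The remaining parts of $j(p)$ are images of tails, and Lemma 2 gives the required inequalities for them.

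Let $A=(j(P)_{>\kappa},\preceq)$, as in Lemma 3 applied in $M$. The next level above $\kappa$ in $M$ exceeds $\lambda$, so $A$ is $\lambda^+$-closed in $M$. By GCH,
$$|\mathcal P(A)\cap M|\le|j(\lambda^+)|=\lambda^+.$$
By (F4), there is an $M$-generic $H_A\subseteq A$ in $V$ with $m\in H_A$.

Now let $c\times g$ be any $W$-generic filter on $C\times L$. Together with $G$, it gives through $d$ a $V$-generic filter $F$ on $j(P)_{\le\kappa}$. Since $H_A\in V$, the product $F\times H_A$ is $M$-generic. By Lemma 3(b), it projects to an $M$-generic $J\subseteq j(P)$. By (4), $j''G\subseteq J$.

Thus, in $W[c\times g]$, the embedding lifts to $j:W\to M[J]$. The required ultrafilter is
$$\{X\in\mathcal P(P_\kappa(\lambda))^W:j''\lambda\in j(X)\}.\qquad∎$$

### 6.2. Genericity of the germ

Let $V_1=V[G\cap B_\kappa]$ and $R=R_\kappa\in V_1$. Let $H\in W$ be the generic filter on the tooth ${}^\kappa R/\mathrm{bd}$. The point of the next lemma is that it applies to dense sets from the *final* model, including those defined from $H$.

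**Lemma 7.** *If $\langle D_\xi:\xi<\kappa\rangle\in W$ is a sequence of dense open subsets of $R$, then some $s\in H$ has $s_\xi\in D_\xi$ for all $\xi<\kappa$.*

*Proof.* Let $P^+$ be $P$ with ${}^\kappa R/\mathrm{bd}$ replaced by ${}^\kappa R$. The identity map $P^+\to P$ is a projection: given $q\le_P p$, replace $q_\xi$ by $p_\xi$ on this tooth wherever $q_\xi\not\le p_\xi$.

So, in a generic extension of $W$, there is a $V$-generic $G^+\subseteq P^+$ projecting to $G$. Let $H^+\subseteq H$ be its filter on ${}^\kappa R$, and let $h_\xi\subseteq R$ be the $\xi$-th coordinate of $H^+$.

Fix $\xi$. Replacing the $\xi$-th entry of a condition by $1$ gives an equivalent condition of $P$. Hence $G$ can be computed from $G^+$ with that entry omitted. Regard the $\xi$-th copy of $R$ as a separate tooth. By Lemma 1(a), $h_\xi$ is generic over a model containing $G$, and therefore **$h_\xi$ is generic over $W$**.

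Choose $r_\xi\in h_\xi\cap D_\xi$ for each $\xi$. Lemma 3(c), applied to $P^+$, shows that $\langle r_\xi:\xi<\kappa\rangle$ belongs to $V[G^+_{\le\kappa}]=V[G_{\le\kappa}]$. By (1), this is an extension of $V_1$ by a poset of size at most $\kappa$. So there is a sequence $\langle X_\xi:\xi<\kappa\rangle\in V_1$ with $r_\xi\in X_\xi\subseteq R$ and $|X_\xi|\le\kappa$ in $V_1$.

Since $R$ is $\kappa^+$-closed in $V_1$, the set
$$\{s\in{}^\kappa R:\text{for all }\xi\text{ and all }x\in X_\xi,\ s_\xi\le x\text{ or }s_\xi\perp x\}$$
is dense, and it belongs to $V_1$. Take $s$ in its intersection with $H^+$. Both $s_\xi$ and $r_\xi$ lie in $h_\xi$, so $s_\xi\le r_\xi$. Thus $s\in H$ and $s_\xi\in D_\xi$ for every $\xi$. ∎

### 6.3. A generic filter over an ultrapower

**Lemma 8.** *In $W$ there are an ultrapower $i:W\to N^*$ by a normal measure on $\kappa$ and an $N^*$-generic filter on $i(C\times L)$.*

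*Proof.* In $V$, take a normal ultrapower $i:V\to N$ at $\kappa$ such that $\kappa$ is not measurable in $N$.

*Lifting $i$.* In $N$, the cardinal $\kappa$ is an inactive site. At level $\kappa$, the main trunk and $i(C_\kappa)$ are therefore trivial, while $i(L_\mu)$ uses exactly $\mathrm{Add}(\kappa)$ for each $\mu\in K\cap\kappa$.

Let $S=i(P^\sharp_{\le\kappa})$. In $N$ this is a decorated forcing for the set $i(K\cap(\kappa+1))$, so Lemma 3 applies to it. There is an isomorphism
$$d:P_{\le\kappa}\to S_{\le\kappa}$$
which, in each copy of each $R_\mu$ with $\mu<\kappa$, renames the tooth at $\kappa$ as trunk stage $\kappa$.

For each such $\mu$, apply Lemma 2 in $V^{B_\mu}$ to $(R_\mu)_{\le\kappa}$, with $\nu=\kappa$. Using constant sequences as before, we get $m\in S_{>\kappa}$ with
$$d(p)\wedge m\le i(p)\quad\text{for all }p\in P_{\le\kappa}.$$

In $N$, the poset $(S_{>\kappa},\preceq)$ is $\kappa^+$-closed and has size at most $i(\kappa)$. Also $|i(\kappa^+)|=\kappa^+$. By (F4), it has an $N$-generic filter in $V$ containing $m$.

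Combine this filter with $d''G_{\le\kappa}$ and project. We obtain in $V[G_{\le\kappa}]$ an $N$-generic filter on $S$. Write it as $G^**c$, where $G^*\subseteq i(P_{\le\kappa})$ and $c$ is the filter on the extra Cohen tooth. Since $i''G_{\le\kappa}\subseteq G^*$, the embedding lifts to
$$i:V[G_{\le\kappa}]\to N[G^*],$$
and $c$ is $i(C)$-generic over $N[G^*]$.

This lift is definable in $V[G_{\le\kappa}]$, and every element of its target has the form $i(f)(\kappa)$. So it is a normal ultrapower. By Lemma 3(c), the quotient forcing from $V[G_{\le\kappa}]$ to $W$ adds no $\kappa$-sequences of ordinals. By (F5), the embedding lifts further to the ultrapower $i:W\to N^*$ by a normal measure $E\in W$.

*A generic filter on $i(L)$.* For $r\in R$, let $\mathrm{tr}(r)\in L$ be its trunk part. In $W$, let $g$ be the upward closure in $i(L)$ of
$$\{[\xi\mapsto\mathrm{tr}(s_\xi)]_E:s\in H\}.$$
This is a filter, because $H$ is a filter and $E$ contains all final segments of $\kappa$.

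Every dense open subset of $i(L)$ in $N^*$ is represented by a sequence $\langle D_\xi:\xi<\kappa\rangle\in W$ of dense open subsets of $L$. Lemma 7, applied to the sets $\mathrm{tr}^{-1}[D_\xi]$, shows that $g$ meets it. Hence $g$ is $N^*$-generic.

*Mutual genericity.* Apply Lemma 3(c) to $P$ with the single extra tooth $L$. Since $|C|=\kappa$, every subset of $C$ in an $L$-generic extension of $W$ belongs to $\mathcal P(C)^{V[G_{\le\kappa}]}$. By elementarity, every subset of $i(C)$ in $N^*[g]$ belongs to $N[G^*]$. So $c$ is generic over $N^*[g]$, and $c\times g\in W$ is the required filter. ∎

**Proposition 9.** *In $W$, the cardinal $\kappa$ is $\lambda$-strongly compact.*

*Proof.* Take $i:W\to N^*$ and $c\times g$ from Lemma 8. Apply $i$ to the statement of Lemma 6. In $N^*[c\times g]\subseteq W$ there is then a fine ultrafilter $U^*$ on the subsets of $i(P_\kappa(\lambda))$ lying in $N^*$. It is closed under intersections of sequences in $N^*$ of length less than $i(\kappa)$.

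In $W$, define
$$U=\{X\subseteq P_\kappa(\lambda):i(X)\in U^*\}.$$
This is an ultrafilter. It is fine because $i$ sends $\{x:\zeta\in x\}$ to $\{x:i(\zeta)\in x\}$.

If $\beta<\kappa$ and $X_\nu\in U$ for $\nu<\beta$, then
$$\langle i(X_\nu):\nu<\beta\rangle=i(\langle X_\nu:\nu<\beta\rangle)\in N^*.$$
Hence $i(\bigcap_\nu X_\nu)=\bigcap_\nu i(X_\nu)\in U^*$, and $U$ is $\kappa$-complete. ∎

## 7. Proof of the Theorem and the Corollary

**The set case.** Force with $P$. By Lemma 4, cofinalities and GCH are preserved. By Lemma 5(a), every measurable cardinal belongs to $K$.

In Section 6, the upper restriction on $\lambda$ was used only to ensure that $(\sup K,\lambda]$ contains no $V$-measurable cardinal. Under the hypothesis of the Theorem this holds for every $\lambda$. So Proposition 9 applies to all sufficiently large regular $\lambda$, and every member of $K$ is strongly compact.

**The class case.** Use global choice to select the Laver functions, and carry out the same recursion. For $\rho\in K$, the poset $P_{\le\rho}$ is exactly the forcing associated with the set $K\cap(\rho+1)$. These posets form a chain of complete suborders. Let $P$ be their union. Lemma 3(a,b) holds for $P$, since any set of conditions lies in one $P_{\le\rho}$.

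We check that $P$ is pretame. That is, given $p\in P$ and a sequence $\langle D_\nu:\nu<\beta\rangle$ of dense classes, we find $q\le p$ and sets $d_\nu\subseteq D_\nu$ that are predense below $q$.

Choose an infinite $\gamma\ge\beta$ with $p\in P_{\le\gamma}$, and let $\eta$ be the next level. There are fewer than $\eta$ pairs $(s,\nu)\in P_{\le\gamma}\times\beta$. Build a $\preceq$-descending sequence in $P_{>\gamma}$, treating each pair in turn. At the step for $(s,\nu)$, with current condition $a$, choose $t\in D_\nu$ below $s\wedge a$ and put $t$ into $d_\nu$. Then use (2) to pass to $a'\preceq a$ with $t_{\le\gamma}\wedge a'\le t$. Let $a^*$ be a lower bound of the whole sequence, and put $q=p\wedge a^*$.

Suppose $u\le q$ and $\nu<\beta$. By (2), there is $a''\preceq a^*$ with $u_{\le\gamma}\wedge a''\le u$. If $t$ was chosen for the pair $(u_{\le\gamma},\nu)$, then $t_{\le\gamma}\wedge a''$ extends both $t$ and $u$. So $d_\nu$ is predense below $q$.

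Pretame forcing satisfies the forcing theorem and preserves the axioms of ZF other than Power Set [F, Chapter 2]. Let $G\subseteq P$ be generic. Every set in $V[G]$ lies in some $V[G_{\le\rho}]$, so Choice holds. By Lemma 3(c), for each $\rho\in K$ the models $V[G]$ and $V[G_{\le\rho}]$ have the same $\rho$-sequences of ordinals. This gives Power Set. With Lemma 4, it also gives preservation of cofinalities and GCH, and shows that the two models have the same $V_\rho$.

Apply Lemma 5 and Proposition 9 to $K\cap(\rho+1)$. In $V[G]$, the measurable cardinals below $\rho$ are exactly the members of $K\cap\rho$, and each $\kappa\in K\cap\rho$ is $\lambda$-strongly compact for all $\lambda\in[\kappa,\rho)$. Since $K$ is unbounded, the Theorem follows. ∎

**Proof of the Corollary.** The standard class iteration forcing GCH preserves all supercompact cardinals (see [Me]), so we may assume GCH.

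For (1), let $K$ consist of the first $\omega$ supercompact cardinals. If there is an inaccessible cardinal above $\sup K$, cut the universe at the least one. Apply the set case.

For (2), let $K$ be the class of supercompact cardinals. If $K$ has an inaccessible limit point, let $\delta$ be the least one, and work in $(V_\delta,V_{\delta+1})$ with $K\cap\delta$. Otherwise, add a global well-order without adding sets. Apply the class case. ∎

In these models no measurable cardinal $\kappa$ is a limit of measurable cardinals, so by GCH none is $\kappa^+$-supercompact. The equivalence between $\lambda$-strong compactness and $\lambda$-supercompactness obtained in [AS] therefore fails at every measurable $\kappa$ and every cardinal $\lambda>\kappa$.
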